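% Claude. Autonomous unpublished manuscript
\input amstex
\documentstyle{amsppt}
\magnification=\magstep1
\NoRunningHeads
\topmatter
\title
Spectral multiplicities for mixing transformations: a short proof
\endtitle
\abstract
We give a short self-contained proof of Danilenko's theorem that every set of positive integers containing $1$ or $2$ is the set of spectral multiplicities of a transformation which is mixing of all orders. One argument covers both cases, and it applies to {\it every} nonempty set of positive integers.
\endabstract
\endtopmatter
\document

\head 0. Introduction
\endhead

By a {\it transformation} we mean an invertible measure preserving map $S$ of a standard non-atomic probability space. Its Koopman operator $f\mapsto f\circ S$ is unitary on the space $L^2_0$ of square integrable functions with zero mean. We write $\Cal M(S)$ for the essential range of the multiplicity function of this operator. We say that $S$ is {\it mixing of all orders} if
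$$
\int (f_1\circ S^{t_1})\cdots(f_k\circ S^{t_k})\to\int f_1\cdots\int f_k
\quad\text{as }\min_{i\ne j}|t_i-t_j|\to\infty
$$
for all $k$ and all bounded measurable $f_1,\dots,f_k$. Two classical questions ask which sets $E\subset\Bbb N=\{1,2,\dots\}$ are of the form $\Cal M(S)$
\roster
\item"{\bf (Pr1)}" with $S$ ergodic,
\item"{\bf (Pr2)}" with $S$ mixing.
\endroster
Work on (Pr1) began with \cite{Os} and \cite{Ro}. The answer is known to be positive for
\roster
\item"---" the sets containing $1$ \cite{KL},
\item"---" the sets containing $2$ \cite{KaL}, \cite{Da2},
\item"---" the singletons \cite{Ag} and the sets $n\cdot E$ with $1\in E$ \cite{Da1},
\endroster
and for some other families listed in the survey \cite{Da4}. Concerning (Pr2), Danilenko proved in \cite{Da3} that each set containing $1$ or $2$ is realized by a transformation which is mixing of all orders. Tikhonov \cite{Ti2} found mixing realizations of the singletons.

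The proof in \cite{Da3}, of which \cite{Da4} gives an outline, builds compact extensions of rank-one maps and computes weak limits of their powers. It then forces mixing by passing to a limit of such systems. It relies on Adams' theorem on staircases, on multiple mixing for mixing rank-one maps, and on Rudolph's theorem on isometric extensions. The case $2\in E$ requires a second construction, involving Cartesian products and spectral lemmata on tensor products.

We give a proof that needs none of these tools. It makes no use of the special values $1$ and $2$, so we state the result as follows.

\proclaim{Main Theorem}
Let $E$ be a nonempty subset of\, $\Bbb N$, for instance one that contains $1$ or $2$. Then $E=\Cal M(S)$ for some transformation $S$ that is mixing of all orders.
\endproclaim

For general $E$, even (Pr1) is recorded as open in \cite{Da4}, and we know of no later solution. We use only Pontryagin duality, the spectral theorem, the theorems of Baire and Birkhoff, and the existence of infinitely many primes congruent to $1$ modulo a given integer.

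The idea is to fix a shift space with a group of symmetries that encodes $E$, and to choose a generic invariant mixing measure. The symmetries bound the multiplicities from below. To see that generically nothing else contributes, we replace a $\delta$-part of a given measure by a periodic measure, whose spectrum is computed by hand. This multiplies a certain defect by $1-\delta$. We then repeat the step at widely separated time scales. The gains multiply, while the damage to mixing does not accumulate, because an $r$-point correlation sees at most $r-1$ scales.

Several ingredients come from earlier work:
\roster
\item"$\bullet$" Reading multiplicities from orbits of characters goes back to \cite{Os}, \cite{Ro}, \cite{KL}. Our module $B$ is a torsion free variant of the one in \cite{Da3, Lemma~4.2}.
\item"$\bullet$" Removing the multiplicity $1$ by means of a generic action of an auxiliary group is Ageev's idea \cite{Ag}. It was combined with compact extensions in \cite{Da1}. Our use of the group $V$ is closest to \cite{DaS}.
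\item"$\bullet$" Our metric is a version, for correlations of all orders, of the one introduced by Alpern \cite{Al} and Tikhonov \cite{Ti1}. Reaching mixing systems through non-mixing ones with good spectral properties is the method of Ryzhikov \cite{Ry}, developed in \cite{Da3}, \cite{Ti2}, \cite{Ti3}.
\item"$\bullet$" Lemma~3.1 is a form of the Katok--Stepin criterion \cite{KaS}. Approximation by periodic measures and by independent blocks is classical \cite{Pa}.
\endroster

Section~1 describes the shift and its symmetries. Section~2 contains the perturbation argument, which involves no spectral theory. In Section~3 we apply it to periodic measures, and in Section~4 we count the multiplicities. Section~5 contains some remarks.

\head 1. A shift space with symmetries
\endhead

Fix $n\in E$ and an infinite sequence $e_1,e_2,\dots$ whose set of values is $E$. Put $n_0:=n$ and $n_j:=n_{j-1}e_j$. Let $\zeta_j\in\Bbb C$ be a primitive root of unity of order $e_j$. Define an automorphism $\theta$ of the additive group $B_j:=\Bbb Z[\zeta_j]^{n_{j-1}}$ by
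$$
\theta(z_1,\dots,z_{n_{j-1}}):=(\zeta_jz_{n_{j-1}},z_1,\dots,z_{n_{j-1}-1}).
$$
On $B_j$, the power $\theta^{n_{j-1}}$ is multiplication by $\zeta_j$, and $\theta^{n_j}$ is the identity. Let $D_j\subset B_j$ consist of the vectors $(z,0,\dots,0)$. We set
$$
B:=\bigoplus_{j\ge1}B_j,\qquad D:=\bigoplus_{j\ge 1}D_j,\qquad A:=\widehat B.
$$
We regard $b\in B$ as a character of the compact group $A$, and let $\theta$ act on $A$ by $b(\theta a)=(\theta b)(a)$. Let $H\subset A$ be the annihilator of $D$.

Next, choose primes $q_1<q_2<\cdots$ congruent to $1$ modulo $n$ and set
$$
V:=\bigoplus_{j\ge1}\Bbb Z/q_j\Bbb Z=V_m\oplus W_m,
$$
where $V_m$ is the sum of the first $m\ge 0$ summands and $W_m$ is the sum of the others. Let $\theta$ act on each summand as multiplication by a residue of multiplicative order $n$.

The characters of the compact group $N_m:=V_m\times A$ are the pairs $\psi=(\xi,b)\in\widehat V_m\times B$. The orbit $\Cal O(\psi):=\{\psi\circ\theta^s\mid s\in\Bbb Z\}$ is finite.

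\proclaim{Lemma 1.1} Let $m\ge1$ and let $\psi=(\xi,b)\in\widehat N_m$ with $\xi\ne1$.
\roster
\item"\rom{(i)}" For $M\ge m$, distinct extensions of $\psi$ to $N_M$ have distinct orbits.
\item"\rom{(ii)}" Let $b=(b_1,b_2,\dots)\in D$. Then $\#(\Cal O(\psi)\cap(\widehat V_m\times D))$ equals $n$ if $b=0$, and equals $e_j$ if $b_j$ is the last nonzero component of $b$.
\item"\rom{(iii)}" There is $u_m\in N_m$ at which distinct characters of $N_m$ take distinct values.
\endroster
\endproclaim

\demo{Proof}
If $n\mid s$ then $\theta^s$ is the identity on $V$. Otherwise $\theta^s-1$ is invertible on $V_m$, and so $\xi\circ\theta^s\ne\xi$. This gives (ii) for $b=0$. It also gives (i): if $\theta^s$ carries one extension of $\psi$ to another then it fixes $\xi$, hence it is the identity on $V$, and the two extensions coincide.

Let $b_j$ be the last nonzero component of $b\in D$. If $\theta^sb\in D$ then $\theta^sb_j\in D_j$, which forces $s=in_{j-1}$ for an integer $i$. For such $s$, the map $\theta^s$ fixes $\xi,b_1,\dots,b_{j-1}$ and multiplies $b_j$ by $\zeta_j^i$. We get exactly $e_j$ points, which proves (ii).

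Finally, $V_m$ is cyclic and $B$ is free Abelian of countable rank. Take $u_m:=(v,a)$, where $v$ generates $V_m$ and $a$ maps a basis of $B$ to multiplicatively independent points of the circle. Only the trivial character of $N_m$ equals $1$ at $u_m$, and (iii) follows.
\qed
\enddemo

The action of $\theta$ on $V\times A$ extends to a continuous action of the compact group $K:=\varprojlim\Bbb Z/n_j\Bbb Z$, in which we identify $\theta$ with the topological generator $1$. We put $\Gamma:=(V\times A)\rtimes K$. Its subgroups $\Gamma_m:=N_m\rtimes K$ are compact. The group $\Gamma$ acts on the compact Abelian group $Y:=A^V$ by
$$
((v,a)y)(w):=y(w-v)+a,\qquad (ky)(w):=k(y(k^{-1}w)).
$$
It acts coordinatewise on $X:=Y^{\Bbb Z}$, commuting with the shift $(Tx)_t:=x_{t+1}$. Let $\Cal P$ be the set of Borel probability measures on $X$ that are invariant under $T$ and $\Gamma$. It is convex and compact in the weak topology. We write $\mu(f)$ for $\int f\,d\mu$ and $Uf$ for $f\circ T$.

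For $\mu\in\Cal P$ and $\psi\in\widehat N_m$, let
$$
\Cal H_\psi=\Cal H_\psi(\mu):=\{f\in L^2(\mu)\mid f\circ u=\psi(u)f\text{ for all }u\in N_m\}.
$$
For fixed $m$, these spaces form an orthogonal decomposition of $L^2(\mu)$. They are invariant under the Abelian group $\Lambda$ generated by $T$ and $V$. If $\psi\ne1$ then $\Cal H_\psi\subset L^2_0(\mu)$. For $M\ge m$,
$$
\Cal H_\psi=\bigoplus_{\omega\in\widehat N_M,\ \omega\restriction N_m=\psi}\Cal H_\omega,\tag1-1
$$
and the sum is finite. Since $f\mapsto f\circ\theta$ commutes with $U$ and maps $\Cal H_\psi$ onto $\Cal H_{\psi\circ\theta}$,
$$
U\restriction\Cal H_\psi\text{ and }U\restriction\Cal H_{\psi'}\text{ are unitarily equivalent if }\psi'\in\Cal O(\psi).\tag1-2
$$
Applying the projection $f\mapsto\int_{N_m}\overline{\psi(u)}f\circ u\,du$ to a countable dense subset of $C(X)$, we obtain a countable set $\Cal C_\psi\subset C(X)$ which is dense in $\Cal H_\psi(\mu)$ for every $\mu\in\Cal P$.

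\head 2. Generic mixing measures
\endhead

Write $\widehat Y$ as an increasing union of finite sets $\Phi_1\subset\Phi_2\subset\cdots$. By an {\it $r$-character} we mean a function
$$
F(x)=\phi_1(x_{t_1})\cdots\phi_s(x_{t_s}),\qquad s\le r,\quad t_1<\dots<t_s,\quad \phi_i\in\Phi_r\setminus\{1\}.
$$
The numbers $t_{i+1}-t_i$ are the {\it gaps} of $F$. Every character of $X$ is an $r$-character for all large $r$. For $\mu,\nu\in\Cal P$, we let
$$
d_r(\mu,\nu):=\sup\{|\mu(F)-\nu(F)|\mid F\text{ is an $r$-character}\},\qquad d:=\sum_{r\ge1}2^{-r}d_r.
$$
Note that $d_1\le d_2\le\dots\le2$. The topology of the metric $d$ is finer than the weak one. The metric is complete: a Cauchy sequence converges on each character, hence weakly to a point of $\Cal P$, and the convergence is uniform on the $r$-characters for each $r$.

A measure in $\Cal P$ is {\it $\ell$-dependent} if $(x_t)_{t\le0}$ and $(x_t)_{t\ge\ell}$ are independent. If $F$ is split into factors at gaps of length at least $\ell$, then the integral of $F$ against such a measure is the product of the integrals of the factors. Let $\Cal F$ be the set of measures in $\Cal P$ that are $\ell$-dependent for some $\ell$. It contains the Haar measure of $X$. Let $\overline{\Cal F}$ be its $d$-closure. A property is {\it generic} if it holds on a dense $G_\delta$ subset of the complete metric space $(\overline{\Cal F},d)$.

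\proclaim{Lemma 2.1} For each $\mu\in\overline{\Cal F}$, the shift $T$ is mixing of all orders.
\endproclaim

\demo{Proof}
It suffices to consider characters $F_1,\dots,F_k$ of $X$. When the $t_i$ are far apart, $\prod_iF_i\circ T^{t_i}$ is an $r$-character, with $r$ independent of the $t_i$. For $\nu\in\Cal F$, its integral equals $\prod_i\nu(F_i)$ once the $t_i$ are far enough apart. Now choose $\nu$ with $d_r(\mu,\nu)$ arbitrarily small.
\qed
\enddemo

We can return from $\Cal P$ to $\Cal F$ by cutting time into long independent blocks.

\proclaim{Lemma 2.2} There are maps $R_p:\Cal P\to\Cal F$, $p\in\Bbb N$, such that for all $r$,
\roster
\item"\rom{(i)}" $R_p\mu\to\mu$ weakly as $p\to\infty$ for each $\mu\in\Cal P$,
\item"\rom{(ii)}" $d_r(R_p\mu,R_p\nu)\le r\,d_r(\mu,\nu)$ for all $\mu,\nu\in\Cal P$,
\item"\rom{(iii)}" $d_r(R_p\nu,\nu)\to0$ as $p\to\infty$ for each $\nu\in\Cal F$.
\endroster
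\endproclaim

\demo{Proof}
Mark the integers independently, each with probability $1/p$. Let $C$ be the set of $t$ such that $t$ is marked or none of $t-p^2,\dots,t-1$ is marked. This stationary random set meets every interval of $p^2+1$ integers. It contains a given integer with probability at most
$$
\varepsilon_p:=1/p+(1-1/p)^{p^2}\to0.
$$
Partition $\Bbb Z$ into the blocks $[c,c')$, where $c<c'$ are consecutive points of $C$. Let $\mu^C$ be the product of the marginals of $\mu$ on the blocks, and let $R_p\mu$ be the expectation of $\mu^C$. Then $R_p\mu\in\Cal P$.

Given $C$, the families $(x_t)_{t\le0}$ and $(x_t)_{t>p^2}$ are independent. Their conditional laws are determined by $C\cap(-\infty,0]$ and $C\cap(p^2,\infty)$ respectively, and these two random sets are independent. Hence $R_p\mu\in\Cal F$.

The blocks split an $r$-character $F$ into at most $r$ factors $F_i$, which are again $r$-characters, and $\mu^C(F)=\prod_i\mu(F_i)$. This proves (ii). With probability at least $1-(t_s-t_1)\varepsilon_p$ there is only one factor, which proves (i). Finally, let $\nu$ be $\ell$-dependent. With probability at least $1-r\ell\varepsilon_p$, the set $C$ misses all the intervals $(t_i,t_i+\ell]$. Then $F$ is split only at gaps longer than $\ell$, so $\nu^C(F)=\nu(F)$. Thus $d_r(R_p\nu,\nu)\le2r\ell\varepsilon_p$.
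\qed
\enddemo

The next proposition is the key step. The measures $\pi$ in it need not be mixing, and they are only required to be {\it weakly} close to $\nu$.

\proclaim{Proposition 2.3} Let $\Delta:\Cal P\to[0,\infty)$ be upper semicontinuous in the weak topology. Suppose that each weak neighborhood of each $\nu\in\Cal F$ contains a measure $\pi\in\Cal P$ such that
$$
\Delta((1-\delta)\nu+\delta\pi)\le(1-\delta)\Delta(\nu)\quad\text{for all }0<\delta<1.\tag2-1
$$
Then $\Delta(\mu)=0$ for a generic $\mu$.
\endproclaim

\demo{Proof}
For $\varepsilon>0$, the set $\{\Delta<\varepsilon\}$ is open. By Baire's theorem it is enough to show that its intersection with $\overline{\Cal F}$ is dense. So fix $\nu_0\in\Cal F$, $r\in\Bbb N$ and $0<\delta<1$. We will find a measure in $\Cal F\cap\{\Delta<\varepsilon\}$ within $d_r$-distance $3r^2\delta$ of $\nu_0$. This suffices because $d\le d_r+2^{1-r}$.

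Put $c:=\Delta(\nu_0)+1$ and choose $J$ with $(1-\delta)^Jc<\varepsilon$. We construct $\nu_1,\dots,\nu_J\in\Cal F$ and integers $\ell_0<\dots<\ell_J$ such that each $\nu_j$ is $\ell_j$-dependent and, for $0\le j<J$,
\roster
\item"(a)" $\Delta(\nu_{j+1})<(1-\delta)^{j+1}c$,
\item"(b)" $|\nu_{j+1}(F)-\nu_j(F)|<\delta/J$ for each $r$-character $F$ whose gaps are all less than $\ell_j$,
\item"(c)" $d_r(\nu_{j+1},\nu_j)\le3r\delta$.
\endroster
Suppose that $\nu_j$ and $\ell_j$ have been chosen. Up to shifts, (b) involves only finitely many characters. So (a) and (b) are weakly open conditions on $\nu_{j+1}$. By \thetag{2-1}, they are satisfied by $\nu':=(1-\delta)\nu_j+\delta\pi$ for a suitable $\pi$. By Lemma~2.2(i), they are also satisfied by $\nu_{j+1}:=R_p\nu'$ for all large $p$. Since $d_r(\nu',\nu_j)\le2\delta$, parts (ii) and (iii) of that lemma give
$$
d_r(R_p\nu',\nu_j)\le2r\delta+d_r(R_p\nu_j,\nu_j)\le3r\delta
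$$
for large $p$. Choose $\ell_{j+1}>\ell_j$ so that $\nu_{j+1}$ is $\ell_{j+1}$-dependent. This completes the construction, and $\Delta(\nu_J)<\varepsilon$.

Now let $F$ be any $r$-character. There are at most $r-1$ indices $j$ for which $F$ has a gap in $[\ell_j,\ell_{j+1})$. For these we use (c). For any other $j$, split $F$ at its gaps of length at least $\ell_{j+1}$. The integral of $F$ factorizes accordingly under both $\nu_j$ and $\nu_{j+1}$. There are at most $r$ factors and (b) applies to each, so $|\nu_{j+1}(F)-\nu_j(F)|\le r\delta/J$. Summing over $j$, we obtain
$$
|\nu_J(F)-\nu_0(F)|\le(r-1)\cdot3r\delta+J\cdot r\delta/J\le3r^2\delta.\qed
$$
\enddemo

\proclaim{Lemma 2.4} For a generic $\mu$, the action of $V$ on $(X,\mu)$ is ergodic.
\endproclaim

\demo{Proof}
The averages over $V_m$ converge strongly to the projection onto the $V$-invariant functions. So ergodicity means that
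$$
\inf_m\int\bigg|\frac1{\#V_m}\sum_{v\in V_m}F\circ v-\mu(F)\bigg|^2d\mu=0
$$
for each character $F$ of $X$. This is a $G_\delta$ condition on $\mu$.

To prove density, take $\nu\in\Cal F$ and $r\in\Bbb N$. Choose $M$ so that every $\phi\in\Phi_r$ depends only on $y\restriction V_M$. View $X$ as $A^{\Bbb Z\times V}$, and let $\widetilde\nu$ be the product of the marginals of $\nu$ on the strips $\Bbb Z\times(w+V_M)$, $w\in W_M$. The shift and the elements of $\Gamma$ permute these strips and preserve $\nu$, so $\widetilde\nu\in\Cal P$. If $\nu$ is $\ell$-dependent then so is $\widetilde\nu$. Also, $d_r(\widetilde\nu,\nu)=0$. Finally, the infinite group $W_M$ acts on $(X,\widetilde\nu)$ as a Bernoulli shift, hence ergodically.
\qed
\enddemo

\head 3. Cyclic subspaces and periodic measures
\endhead

Consider a unitary representation of a countable Abelian group $\Sigma$ in a separable Hilbert space. Let $Z(h)$ be the smallest closed invariant subspace containing a vector $h$. Such subspaces, including $\{0\}$, are called {\it $\Sigma$-cyclic}. Two closed invariant subspaces are {\it $\Sigma$-disjoint} if their maximal spectral types are mutually singular. For vectors $h_1$ and $h_2$ in two such subspaces, the spectral theorem gives
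$$
Z(h_1+h_2)=Z(h_1)\oplus Z(h_2).\tag3-1
$$
Define the {\it defect} of a pair of vectors by
$$
\Delta_\Sigma(f,f'):=\inf_h\big(\operatorname{dist}(f,Z(h))^2+\operatorname{dist}(f',Z(h))^2\big).
$$
It can be computed inside any closed invariant subspace containing $f$ and $f'$, because projecting $h$ onto that subspace does not increase the distances.

\proclaim{Lemma 3.1} Let $\Cal H_1,\Cal H_2$ be orthogonal closed invariant subspaces with countable dense subsets $\Cal C_1,\Cal C_2$.
\roster
\item"\rom{(i)}" $\Cal H_1$ is $\Sigma$-cyclic if and only if $\Delta_\Sigma$ vanishes on $\Cal C_1\times\Cal C_1$.
\item"\rom{(ii)}" $\Cal H_1$ and $\Cal H_2$ are $\Sigma$-disjoint if and only if $\Delta_\Sigma$ vanishes on $\Cal C_1\times\Cal C_2$.
\item"\rom{(iii)}" If $\Cal H_1$ and $\Cal H_2$ are $\Sigma$-disjoint and $f_i,f_i'\in\Cal H_i$, then
$$
\Delta_\Sigma(f_1+f_2,f_1'+f_2')\le\Delta_\Sigma(f_1,f_1')+\Delta_\Sigma(f_2,f_2').
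$$
\endroster
\endproclaim

\demo{Proof}
Claim (iii) and the ``only if'' parts follow from the definition and \thetag{3-1}. For the ``if'' parts, write the representation as a direct integral over $z\in\widehat\Sigma$. The values of two vectors from one cyclic subspace are linearly dependent at a.e.~$z$. Passing to a.e.\ convergent subsequences, we see that the same holds for $f$ and $f'$ whenever $\Delta_\Sigma(f,f')=0$. For a.e.~$z$, the values of the vectors from $\Cal C_i$ span a dense subspace of the fiber $\Cal H_i(z)$. In case (i), it follows that $\dim\Cal H_1(z)\le1$ a.e. In case (ii), since $\Cal H_1(z)\perp\Cal H_2(z)$, one of these two fibers is zero for a.e.~$z$.
\qed
\enddemo

We will take for $\Sigma$ either $\Lambda$ or the group generated by $T$. In the latter case we say ``$U$-cyclic'' and ``$U$-disjoint''. Note that $\Lambda$-invariant subspaces which are $U$-disjoint are also $\Lambda$-disjoint.

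For $\mu\in\Cal P$ and nontrivial $\psi,\psi'\in\widehat N_m$ with distinct orbits, consider two properties:
\roster
\item"(P1)" $\Cal H_\psi(\mu)$ is $\Lambda$-cyclic,
\item"(P2)" $\Cal H_\psi(\mu)$ and $\Cal H_{\psi'}(\mu)$ are $U$-disjoint.
\endroster
We first obtain each of them for measures built from a single long word.

\proclaim{Lemma 3.2} Fix $m,\psi,\psi'$ as above and one of the properties \rom{(P1), (P2)}. Each weak neighborhood of each $\nu\in\Cal F$ contains a measure $\pi\in\Cal P$ which has this property and for which $U$ has pure point spectrum on $L^2(\pi)$.
\endproclaim

\demo{Proof}
We may assume that the neighborhood is open. For $M\ge m$, define $\rho:Y\to Y$ by $(\rho y)(v+w):=y(v)$ for $v\in V_M$, $w\in W_M$, and apply it to $X$ coordinatewise. The map $\rho$ commutes with $T$ and $\Gamma_M$, and $W_M$ fixes every point of $\rho X$. Hence every probability measure on $\rho X$ that is invariant under $T$ and $\Gamma_M$ belongs to $\Cal P$. The image $\rho\nu$ is such a measure, and it tends weakly to $\nu$ as $M\to\infty$. Fix $M$ for which $\rho\nu$ lies in the neighborhood. Since $\rho\nu$ is ergodic under $T$, Birkhoff's theorem provides $x\in\rho X$ such that
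$$
\frac1p\sum_{t=0}^{p-1}f(T^tx)\to\rho\nu(f)\quad\text{for all }f\in C(X).
$$

Given $\gamma\in\Gamma_M$ and $p\in\Bbb N$, define $\bar x\in\rho X$ by
$$
\bar x_{t+jp}:=\gamma^jx_t,\qquad 0\le t<p,\quad j\in\Bbb Z.
$$
Then $T^p\bar x=\gamma\bar x$. Endow $\Omega:=\Gamma_M\times\{0,\dots,p-1\}$ with the product of the Haar measure and the uniform distribution. Let $\Gamma_M$ act on $\Omega$ by left translations, and let $T$ act by
$$
T(g,t):=(g,t+1)\ \text{ if }t<p-1,\qquad T(g,p-1):=(g\gamma,0).
$$
The map $\Omega\ni(g,t)\mapsto gT^t\bar x\in\rho X$ is equivariant under $T$ and $\Gamma_M$. So the image $\pi$ of the measure on $\Omega$ belongs to $\Cal P$, and $L^2(\pi)$ embeds equivariantly into $L^2(\Omega)$.

For $f\in C(X)$, the function $\bar f:=\int_{\Gamma_M}f\circ g\,dg$ is uniformly continuous. As $\bar x$ and $x$ agree on $[0,p)$, we have
$$
\pi(f)=\frac1p\sum_{t=0}^{p-1}\bar f(T^t\bar x)=\frac1p\sum_{t=0}^{p-1}\bar f(T^tx)+o(1)\to\rho\nu(\bar f)=\rho\nu(f)
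$$
as $p\to\infty$. Thus $\pi$ lies in the neighborhood for large $p$.

It remains to choose $\gamma$. For $\omega\in\widehat N_M$, the space $\Cal H_\omega(\pi)$ embeds into the space of functions on $\Omega$ of the form
$$
(uk,t)\mapsto\omega(u)f(k,t),\qquad u\in N_M,\ k\in K.\tag3-2
$$

To get (P1), take $\gamma:=\theta$. Then $U$ acts on $f$ in \thetag{3-2} as the Koopman operator of the tower of height $p$ over the ergodic rotation of $K$ by $\theta$. This operator has simple pure point spectrum. Hence so does $U$ on each $\Cal H_\omega(\pi)$. The group $V_M$ acts on the summands of \thetag{1-1} by distinct characters. These summands are therefore $\Lambda$-cyclic and pairwise $\Lambda$-disjoint, and (P1) follows from \thetag{3-1}.

To get (P2), take $\gamma:=u_M$ from Lemma~1.1(iii). Since $ku_M=k(u_M)\cdot k$ in $\Gamma_M$, the operator $U^p$ multiplies the function \thetag{3-2} by $(\omega\circ k)(u_M)$. So the spectrum of $U^p$ on $\Cal H_\omega(\pi)$ lies in the finite set $\{\chi(u_M)\mid\chi\in\Cal O(\omega)\}$. In particular, $U$ has pure point spectrum. By the choice of $u_M$, distinct orbits give disjoint finite sets. An extension of $\psi$ and an extension of $\psi'$ always have distinct orbits, so (P2) follows from \thetag{1-1}.
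\qed
\enddemo

\proclaim{Proposition 3.3} A generic $\mu$ satisfies \rom{(P1)} and \rom{(P2)} for all $m\ge1$ and all nontrivial $\psi,\psi'\in\widehat N_m$ with distinct orbits.
\endproclaim

\demo{Proof}
For (P1), take $\Sigma=\Lambda$ and $f,f'\in\Cal C_\psi$. For (P2), let $\Sigma$ be generated by $T$ and take $f\in\Cal C_\psi$, $f'\in\Cal C_{\psi'}$. Let $\Delta(\mu)$ be the defect $\Delta_\Sigma(f,f')$ computed in $L^2(\mu)$. There are countably many choices in all. So, by Lemma~3.1(i) and (ii), it suffices to check that $\Delta$ satisfies the hypotheses of Proposition~2.3.

We have
$$
\Delta(\mu)=\inf_{h,P,P'}\int\big(|f-Ph|^2+|f'-P'h|^2\big)\,d\mu,
$$
where $h$ runs over $C(X)$, and $P,P'$ run over the finite linear combinations of the operators of composition with elements of $\Sigma$. As an infimum of weakly continuous functions, $\Delta$ is upper semicontinuous.

Let $\nu\in\Cal F$ and take $\pi$ from Lemma~3.2, so that $\Delta(\pi)=0$. The map
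$$
h\mapsto\sqrt{1-\delta}\,h\oplus\sqrt\delta\,h
$$
embeds $L^2((1-\delta)\nu+\delta\pi)$ isometrically and equivariantly into $L^2(\nu)\oplus L^2(\pi)$. It sends $f$ and $f'$ into $L^2_0(\nu)\oplus L^2(\pi)$. The spectrum of $U$ is continuous on the first summand, because $\nu$ is mixing, and it is pure point on the second. So the summands are $\Sigma$-disjoint, and Lemma~3.1(iii) gives
$$
\Delta((1-\delta)\nu+\delta\pi)\le(1-\delta)\Delta(\nu)+\delta\Delta(\pi)=(1-\delta)\Delta(\nu).\qed
$$
\enddemo

\head 4. Mixing transformations with a prescribed set of spectral multiplicities
\endhead

By Baire's theorem, we can fix $\mu\in\overline{\Cal F}$ satisfying the conclusions of Lemma~2.4 and Proposition~3.3.

\proclaim{Lemma 4.1} If $\psi=(\xi,b)\in\widehat N_m$ and $\xi\ne1$, then $\Cal H_\psi$ is $U$-cyclic.
\endproclaim

\demo{Proof}
By (P1), there is a vector $h$ that generates $\Cal H_\psi$ under $\Lambda$. Let $Z$ be the $U$-cyclic subspace generated by $h$. For $M\ge m$, the summands of \thetag{1-1} are pairwise $U$-disjoint by Lemma~1.1(i) and (P2). By \thetag{3-1}, $Z$ contains the components of $h$ in these summands. Each $v\in V_M$ multiplies these components by scalars, so $h\circ v\in Z$. As $M$ is arbitrary, $Z$ contains the whole $\Lambda$-orbit of $h$. Hence $Z=\Cal H_\psi$.
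\qed
\enddemo

\demo{Proof of Main Theorem}
Let $S$ be the factor of $(X,\mu,T)$ on the space $X/H$ of orbits of the compact group $H$. It is mixing of all orders by Lemma~2.1.

For $m\ge1$, let $\Psi_m$ be the set of $(\xi,b)\in\widehat V_m\times D$ such that $\xi\ne1$ and $\xi$ is trivial on $V_{m-1}$. The sum of the $\Cal H_\psi$, $\psi\in\Psi_m$, consists of the $H$-invariant functions that are $V_{m-1}$-invariant and orthogonal to all $V_m$-invariant functions. Since $V$ acts ergodically,
$$
L^2_0(X/H)=\bigoplus_{m\ge1}\ \bigoplus_{\psi\in\Psi_m}\Cal H_\psi.\tag4-1
$$
By Lemma~4.1, $U$ has simple spectrum on each nonzero summand. Summands whose characters lie in the same orbit are unitarily equivalent by \thetag{1-2}.

Any other two summands $\Cal H_\psi$ and $\Cal H_{\psi'}$ are $U$-disjoint. If $\psi$ and $\psi'$ belong to the same $\Psi_m$, this is (P2). Let $\psi\in\Psi_m$ and $\psi'\in\Psi_M$ with $m<M$. Every extension of $\psi$ to $N_M$ is nontrivial on $V_{M-1}$, and so it lies outside $\Cal O(\psi')$. Disjointness now follows from (P2) and \thetag{1-1}.

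The set $\Cal O(\psi)\cap\Psi_m$ equals $\Cal O(\psi)\cap(\widehat V_m\times D)$ for $\psi\in\Psi_m$. Therefore
$$
\Cal M(S)=\{\#(\Cal O(\psi)\cap(\widehat V_m\times D))\mid m\ge1,\ \psi\in\Psi_m,\ \Cal H_\psi\ne\{0\}\}.
$$
By Lemma~1.1(ii), $\Cal M(S)\subset E$.

Conversely, take $j\ge1$ and $0\ne b\in D_j$. The function $x\mapsto b(x_0(0))$ has modulus one, and the action of $a\in A$ multiplies it by $b(a)$. Hence it is a nonzero element of $L^2_0(X/H)$, and its nonzero components in \thetag{4-1} lie in summands of the form $\Cal H_{(\xi,b)}$. Lemma~1.1(ii) now gives $e_j\in\Cal M(S)$. Thus $\Cal M(S)=E$.

Finally, the measure on $X/H$ is non-atomic, because $S$ is mixing and $L^2_0(X/H)\ne\{0\}$.
\qed
\enddemo

\head 5. Concluding remarks
\endhead

\roster
\item
The theorem of \cite{Da3} is the case $n\in\{1,2\}$. There one can take for $q_j$ the odd primes, with $\theta$ acting on $V$ as the identity or as $v\mapsto-v$ respectively. No other step depends on the value of $n$.
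\item
Section~5 of \cite{Da3} asks whether the sets $n\cdot E$ with $1\in E$ and $n>2$ have mixing realizations. Main Theorem shows that they do.
\item
The transformations in \cite{Da3} are produced by an inductive cutting-and-stacking construction and are extensions of rank-one maps. Ours come from a category argument, and we do not claim that they have this additional structure.
\endroster

\Refs
\widestnumber\key{KaL}

\ref\key Ag \by O. N. Ageev \paper The homogeneous spectrum problem in ergodic theory \jour Invent. Math. \vol 160 \yr 2005 \pages 417--446\endref

\ref\key Al \by S. Alpern \paper Conjecture: in general a mixing transformation is not two-fold mixing \jour Ann. Probab. \vol 13 \yr 1985 \pages 310--313\endref

\ref\key Da1 \by A. I. Danilenko \paper Explicit solution of Rokhlin's problem on homogeneous spectrum and applications \jour Ergodic Theory Dynam. Systems \vol 26 \yr 2006 \pages 1467--1490\endref

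\ref\key Da2 \bysame \paper On new spectral multiplicities for ergodic maps \paperinfo arXiv:0904.4808\endref

\ref\key Da3 \bysame \paper New spectral multiplicities for mixing transformations \paperinfo arXiv:0908.1640\endref

\ref\key Da4 \bysame \paper A survey on spectral multiplicities of ergodic actions \paperinfo arXiv:1104.1961\endref

\ref\key DaS \by A. I. Danilenko and A. V. Solomko \paper Ergodic Abelian actions with homogeneous spectrum \paperinfo arXiv:1001.2259\endref

\ref\key KaL \by A. Katok and M. Lema\'nczyk \paper Some new cases of realization of spectral multiplicity function for ergodic transformations \jour Fund. Math. \vol 206 \yr 2009 \pages 185--215\endref

\ref\key KaS \by A. B. Katok and A. M. Stepin \paper Approximations in ergodic theory \jour Russian Math. Surveys \vol 22 \yr 1967\endref

\ref\key KL \by J. Kwiatkowski, Jr. and M. Lema\'nczyk \paper On the multiplicity function of ergodic group extensions, II \jour Studia Math. \vol 116 \yr 1995 \pages 207--215\endref

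\ref\key Os \by V. I. Oseledets \paper On the spectrum of ergodic automorphisms \jour Dokl. Akad. Nauk SSSR \vol 168 \yr 1966 \pages 1009--1011\endref

\ref\key Pa \by K. R. Parthasarathy \paper On the category of ergodic measures \jour Illinois J. Math. \vol 5 \yr 1961 \pages 648--656\endref

\ref\key Ro \by E. A. Robinson, Jr. \paper Ergodic measure preserving transformations with arbitrary finite spectral multiplicities \jour Invent. Math. \vol 72 \yr 1983 \pages 299--314\endref

\ref\key Ry \by V. V. Ryzhikov \paper Weak limits of powers, simple spectrum of symmetric products, and rank-one mixing constructions \jour Sb. Math. \vol 198 \yr 2007 \pages 733--754\endref

\ref\key Ti1 \by S. V. Tikhonov \paper A complete metric in the set of mixing transformations \jour Sb. Math. \vol 198 \yr 2007 \pages 575--596\endref

\ref\key Ti2 \bysame \paper Mixing transformations with homogeneous spectrum \jour Sb. Math. \vol 202 \yr 2011 \pages 1231--1252\endref

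\ref\key Ti3 \bysame \paper Approximation of mixing transformations \jour Math. Notes \vol 95 \yr 2014 \pages 255--269\endref

\endRefs
\enddocument
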